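\documentclass{amsart}
\usepackage{amssymb}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\h{\mathfrak h}
\def\O{\mathcal O}\def\L{\mathcal L}\def\M{\mathcal M}\def\N{\mathcal N}
\def\R{\mathcal R}\def\B{\mathcal B}\def\cF{\mathcal F}
\def\GL{\mathrm{GL}}\def\Fl{\mathrm{Fl}}\def\Loc{\mathrm{Loc}}
\def\RHom{R\mathrm{Hom}}\def\Cl{\mathrm{Cl}}\def\Sh{\mathrm{Sh}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem{Example}{Example}

\begin{document}
\title[Potential automorphy for Hodge numbers at most two]{Potential automorphy for Hodge numbers at most two, and K3 surfaces of Picard number 16}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the potential automorphy of ordinary, odd, polarizable Galois representations of even dimension and large image whose Hodge--Tate weights have multiplicity at most two. The main step is a classicality theorem for $U(m,m)$ which allows any number of repeated weights, over a totally real field of any degree. We apply this to K3 surfaces of Picard number $16$, abelian fourfolds of Weil type, and Calabi--Yau threefolds with $h^{2,1}=2$.
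\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a K3 surface over a totally real field. The essential part of its zeta function comes from the Galois representation on the transcendental lattice $T_X$. Livn\'e, Sch\"utt and Yui \cite{LSY} proved modularity for the K3 surfaces on which a non-symplectic automorphism, trivial on algebraic cycles, makes $T_X$ a module of rank one over a cyclotomic ring. These surfaces are of CM type. Beyond CM type, the obstacle is that the Hodge numbers $(1,\mathrm{rank}\,T_X-2,1)$ are large. There are two main cases in which potential automorphy is known for odd polarizable motives of dimension greater than two:

\smallskip
(I) All Hodge numbers are at most one. Here there is a general theorem in every dimension, due to Barnet-Lamb, Gee, Geraghty and Taylor \cite{BLGGT}.

\smallskip
(II) The motive is symplectic with Hodge numbers $(2,2)$. This is the theorem of Boxer, Calegari, Gee and Pilloni on abelian surfaces \cite{BCGP1}, which Gu \cite{Gu} extended to K3 surfaces of Picard number at least $17$.

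\smallskip
Our aim is to treat Hodge numbers at most two, in any even dimension and with any pattern of repetitions (Theorems \ref{T:lift} and \ref{T:pot}). This is the full range of weights which cuspidal tempered representations can contribute to the coherent cohomology of unitary Shimura varieties. For a K3 surface of Picard number $16$, the half-spin representation of $T_X$ has Hodge numbers $(2,2)$ and is in general not symplectic. We prove its potential automorphy under a condition on the real structure (Theorem \ref{T:K3}).

Known lifting theorems attach a $p$-adic eigenform to the Galois representation. The problem is to show that this form is classical (Theorem \ref{T:class}). Pan \cite{Pan} solved it for modular forms of weight one by computing the Sen operator on completed cohomology. His method was carried over to $\mathrm{GSp}_4$ over $\Q$ in \cite{BCGP2}, using Verma modules and localization on the flag variety, and Jiang \cite{Ji} proved classicality theorems for Hilbert modular varieties. We follow this strategy.

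Potential automorphy forces us to cross many walls at once. Each wall contributes a square-zero operator. We compute these operators from the Galois representation (Lemmas \ref{L:morita} and \ref{L:nonexact}), adapting the plectic method of Jiang and Pan \cite{JP}; that paper also records Boxer's observation that unitary groups carry operators of higher order. We then combine the operators, by means of a Clifford algebra, into a single differential on a module in category $\O$. Its homology consists of a finite-dimensional representation, which accounts for classical forms, and of modules which are excluded by a slope bound (Lemma \ref{L:cells}). The bound uses tubes around Schubert varieties, as in higher Coleman theory \cite{BP}.

\section{Galois representations with Hodge numbers at most two}

Let $F$ be a totally real or CM field, $F^+$ its maximal totally real subfield, and $\tilde F$ its normal closure over $\Q$. Fix a prime $p$, an isomorphism $\overline\Q_p\cong\C$, and an integer $n=2m\geq4$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. We consider continuous representations $\rho:G_F\to\GL_n(\overline\Q_p)$, unramified almost everywhere, with the following properties.

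\begin{itemize}
\item[(a)] $\rho$ is polarizable and totally odd in the sense of \cite[\S2.1]{BLGGT}, with de Rham multiplier $\mu$. It is pure of some weight at almost all places.
\item[(b)] For each $v\mid p$, the restriction $\rho|_{G_{F_v}}$ is Hodge--Tate and upper triangular, with de Rham characters $\psi_{v,1},\dots,\psi_{v,n}$ on the diagonal. No quotient $\psi_{v,i}/\psi_{v,j}$ with $i\ne j$ has finite order. For each embedding $\tau$ of $F_v$, the weights $h_{\tau,j}$ of the $\psi_{v,j}$ satisfy
\[h_{\tau,j}\le h_{\tau,j+1},\qquad h_{\tau,j}<h_{\tau,j+2}.\]
\item[(c)] The connected algebraic monodromy group of $\rho$ has derived group $\mathrm{SL}_n$, or $n\ge6$ and it has derived group $\mathrm{Sp}_n$ or $\mathrm{SO}_n$.
\item[(d)] $p\ge2(n+1)$, the reduction $\bar\rho$ is irreducible over $\tilde F(\zeta_p)$, and $\zeta_p\notin F^{\rm ad}$. Here $F^{\rm ad}$ is the normal closure over $\Q$ of the field cut out by $\mathrm{ad}\,\bar\rho$.
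\end{itemize}

We call $\rho$ \emph{automorphic} if it corresponds at almost all places to $\pi\otimes|\det|^{(1-n)/2}$ for a cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb A_F)$.

\begin{Theorem}[Automorphy lifting]\label{T:lift}
Let $F$ be CM and let $\rho$ satisfy (a)--(d). Suppose that $(\bar\rho,\bar\mu)$ comes from an ordinary, regular algebraic, polarized cuspidal automorphic representation. Then $\rho$ is automorphic.
\end{Theorem}

\begin{Theorem}[Potential automorphy]\label{T:pot}
Let $\rho$ satisfy (a)--(d). There is a finite Galois extension $F'/F$, with $F'$ a CM field, such that $\rho|_{G_{F''}}$ is automorphic whenever $F\subset F''\subset F'$ and $F'/F''$ is solvable. The function $L(\rho,s)$ extends meromorphically to $\C$.
\end{Theorem}

In the following two cases we can prove that a suitable prime $p$ exists.

\begin{Theorem}[K3 surfaces]\label{T:K3}
Let $X$ be a K3 surface over a totally real field $F$, of geometric Picard number $16$ and with $\mathrm{End}_{\rm Hdg}(T_X\otimes\Q)=\Q$. Assume that every complex conjugation has trace $0$ on $T_X$, so that the determinant of $T_X(1)$ cuts out a CM quadratic extension $K/F$. Then $T_X$ corresponds to an automorphic representation of $\GL_6$ over a finite CM extension of $K$, and $\zeta(X_K,s)$ extends meromorphically to $\C$.
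\end{Theorem}

\begin{Theorem}[Weil fourfolds]\label{T:Weil}
Let $A$ be an abelian fourfold over a totally real field $F$. Assume that its geometric endomorphism algebra is an imaginary quadratic field acting with multiplicities $(2,2)$, and that the endomorphisms have as field of definition a CM quadratic extension $K/F$. Then $L(H^1(A),s)$ extends meromorphically to $\C$.
\end{Theorem}

\begin{Example}
Let $X$ be the resolved double plane $w^2=l_1\cdots l_6$, for six rational lines in general position. If the Picard number is $16$, then the covering involution is non-symplectic and trivial on algebraic cycles. Suppose the sextic is positive on $b$ of the $16$ real regions. Then $X(\mathbb R)$ has Euler number $2b-30$, so by the Lefschetz formula complex conjugation has trace $2b-16$ on $T_X$. The trace condition is thus $b=8$. This value occurs: deforming $l_1$ into $-l_1$ changes $b$ into $16-b$ in steps of one.
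\end{Example}

\begin{Example}
Let $f,g\in\Q[x]$ be cubics with $fg$ separable. Theorem \ref{T:Weil} applies to the genus four curve $y^3=f(x)g(x)^2$ whenever its Jacobian has geometric endomorphism algebra $\Q(\zeta_3)$.
\end{Example}

\begin{Example}
Let $Y/\Q$ be a Calabi--Yau threefold with $h^{2,1}=2$. Then $H^3(Y)$ has Hodge numbers $(1,2,2,1)$ and satisfies (a). Suppose that for one prime $p\ge17$ the image mod $p$ contains $\mathrm{Sp}_6(\F_p)$, the reduction is good and ordinary, and no ratio of two Frobenius eigenvalues on $H^3$ is a root of unity. Then (b)--(d) hold, and $L(H^3(Y),s)$ is meromorphic.
\end{Example}

\begin{Remark}
We make no claim about local factors at bad places. In Theorem \ref{T:K3} we do not obtain the zeta function over $F$ itself. The proofs use the endoscopic classification for quasi-split unitary groups \cite{Mok}, whose remaining inputs are supplied by \cite{AGIKMS} and \cite{HD}.
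\end{Remark}

\section{Hida families}\label{s:hida}

In this section we place $\rho$ in the completed cohomology of $U(m,m)$. The hypotheses of Theorem \ref{T:lift} are in force until the end of section \ref{s:class}.

By (d) there is a prime $\ell\not\equiv1\bmod p$, completely split in $F$, such that $\bar\rho$ is unramified with scalar Frobenius at all places above $\ell$. We twist $\rho$ by an algebraic character and make the usual solvable CM base change \cite[\S2.4]{BLGGT}, \cite[\S9]{Th1}. We keep $\ell$ split and $\bar\rho(G_{F(\zeta_p)})$ unchanged. The base change will be undone in Lemma \ref{L:descent}. Thus we may assume:
\begin{itemize}
\item $\rho^c\cong\rho^\vee\varepsilon^{1-n}$;
\item $F^+\neq\Q$, and $F/F^+$ is unramified at all finite places;
\item $F$ contains an imaginary quadratic field $F_0$ in which $p$ splits;
\item the conclusion of the following theorem holds.
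\end{itemize}

\begin{Theorem}[Geraghty, Thorne]\label{T:GT}
After such a base change, $\rho$ and the restrictions of the $\psi_{v,j}$ to inertia come from a point of Hida's ordinary Hecke algebra for a definite unitary group. The group is quasi-split at all finite places, and the level is hyperspecial at inert places.
\end{Theorem}

This is the $\Lambda$-adic lifting theorem \cite{Ge}, \cite[Thm.~8.6]{Th1}. It does not require regular weights, since for large $[F_v:\Q_p]$ its local lifting ring contains all triangular lifts \cite[Prop.~3.14]{Th2}.

Let $G=\mathrm{Res}_{F^+/\Q}U(m,m)$ be quasi-split. Its Shimura varieties $\Sh_K$ have dimension $d=m^2[F^+:\Q]$ and are defined over $F_0$. Fix $F_0\subset\overline\Q\subset C=\C_p$, and let $\Sigma$ be the set of embeddings of $F$ extending that of $F_0$. Then
\[G(\Q_p)=\prod_v\GL_n(F_v),\qquad \g=\mathrm{Lie}\,G_C=\prod_{\tau\in\Sigma}\mathfrak{gl}_n,\]
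where $v$ runs over the places induced by $\Sigma$. Let $B=TN$ be the upper triangular subgroup and $N_0$ the group of integral points of $N$. Let $W$ be the Weyl group, $\delta$ the half sum of positive roots, and $w\cdot\eta=w(\eta+\delta)-\delta$. Let $t\in T(\Q_p)$ have components $\mathrm{diag}(p^{n-1},\dots,p,1)$, and write $\langle\eta,t\rangle=v_p(\eta(t))$. This is positive for positive roots $\eta$. The operator $U=\sum_{\nu\in N_0/tN_0t^{-1}}\nu t$ acts on $N_0$-invariants. Define the weight $\lambda$ by
\[(\lambda+\delta)_{\tau,j}=\tfrac{n-1}2-h_{\tau,j}.\]
By (b), $\lambda+\delta$ is dominant, and the set $\Delta_0$ of simple roots orthogonal to it consists of pairwise orthogonal roots. Its stabilizer is the group $W_0$ generated by their reflections.

Fix a neat tame level $K^p$ contained in that of Theorem \ref{T:GT}, and a large finite extension $E/\Q_p$ inside $C$. Let $\mathbb T$ be the spherical Hecke algebra away from a large finite set of primes, and $\bar x$ its maximal ideal attached to $\bar\rho$. Because of the prime $\ell$, a theorem of Caraiani and Scholze \cite[Thm.~1.1, Rem.~1.6]{CS} applies: at every level $K^pK_p$, the mod $p$ cohomology localized at $\bar x$ is concentrated in degree $d$ and agrees with compactly supported cohomology. Hence the localized completed cohomology $\tilde H$, with coefficients in $E$, lies in degree $d$. Over a small $K_p$ it is a finite sum of copies of $C^0(K_p,E)$.

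Hida theory (see \cite{Ge}, \cite[\S\S2, 5]{ACC}) now gives the following.
\begin{enumerate}
\item The dual $\mathbf H$ of the integral ordinary part of $\tilde H$ is finite free over $\Lambda=\O_E[[T_1]]$, for any small open subgroup $T_1\subset T(\Q_p)$. The algebra $\mathbf T$ generated in $\mathrm{End}_\Lambda\mathbf H$ by $\mathbb T$ and $T(\Q_p)$ is reduced. Classical points of regular weight are Zariski dense in it.
\item There are a representation $\rho_{\mathbf T}:G_F\to\GL_n(\mathbf T)$ and characters $\chi_{v,j}:G_{F_v}\to\mathbf T^\times$. At the classical points, $\rho_{\mathbf T}|_{G_{F_v}}$ is upper triangular with diagonal $(\chi_{v,j})_j$.
\end{enumerate}
The classical points of the algebra in Theorem \ref{T:GT} are dense, and they transfer to $G$ at level $K^p$ \cite{La}, \cite{Mok}. So there is a point $x:\mathbf T\to E$ with $\rho_x\cong\rho$. We shrink $T_1$ so that it acts at $x$ through $\lambda$.

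Let $R$ and $\hat\Lambda$ be the completed local rings of $\mathbf T[1/p]$ and $\Lambda[1/p]$ at $x$. The coordinates $y_{\tau,j}\in\hat\Lambda$ of the weight plus $\delta$ are algebraically independent, and the $\tau$-Sen weight of $\chi_{v,j}$ is $y_{\tau,j}-\frac{n-1}2$. Put $H=\mathbf H\otimes_{\mathbf T}R$. This is a non-zero finite free $\hat\Lambda$-module. It is dual to the generalized $x$-eigenspace in $\tilde H^{N_0}$, which consists of locally analytic vectors (cf.~\cite{So}).

\begin{Lemma}\label{L:tri}
In a suitable basis, $\rho_R|_{G_{F_v}}$ is upper triangular with diagonal $(\chi_{v,j})_j$.
\end{Lemma}

{\sl Proof:} By (b) there is $r\in\O_E[G_{F_v}]$ such that the $\chi_{v,j}(r)$ are distinct at $x$. Put $r_j=\prod_{k\neq j}(r-\chi_{v,k}(r))$. For $i>j$ and $g\in G_{F_v}$ we have $\rho_{\mathbf T}(r_igr_j)=0$, since this holds at the classical points. Over $R$, the $r_j$ act as unit multiples of orthogonal idempotents of rank one. \qed

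\medskip
For $\tau\in\Sigma$, let $\rho_\tau$ be the conjugate of $\rho_R$ by $\tau$, restricted to $G_{\tilde F}$. Put $V=\bigotimes_{\tau\in\Sigma}\wedge^m\rho_\tau$. The Shimura datum is determined up to inversion. We normalize it, and twist the Galois action on $H$ by a power of $\varepsilon$, so that the Eichler--Shimura relation reads
\begin{equation}\label{eq:ES}
\text{the characteristic polynomial of $\gamma$ on $V$ annihilates $\gamma$ on $H$.}
\end{equation}
For Frobenius elements at split primes, this is the congruence relation \cite{We}, \cite{DHKZ}. It is applied to the Hodge type datum for $\mathrm{Res}_{F_0/\Q}\mathbb G_m\times G$, whose Shimura variety is the product of $\Sh_K$ with a finite scheme. By Chebotarev, \eqref{eq:ES} holds for all $\gamma\in G_{\tilde F}$.

The next argument is modelled on Nekov\'a\v r's \cite{Ne}.

\begin{Lemma}\label{L:typic}
There is an open subgroup $\Gamma\subset G_{\tilde F}$ such that the map $V\otimes_R\mathrm{Hom}_{R[\Gamma]}(V,H)\to H$ becomes an isomorphism over $\mathrm{Frac}\,\hat\Lambda$.
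\end{Lemma}

{\sl Proof:} Work over an algebraic closure of the residue field at a minimal prime of $R$. Let $\mathbb G$ be the identity component of the Zariski closure of $G_{\tilde F}$ in $\GL(H)\times\prod_\tau\GL_n$.

By Lemma \ref{L:tri}, an open subgroup of the decomposition group at $p$ is triangular in $\prod_\tau\GL_n$. Its diagonal characters are multiplicatively independent, since their Sen weights are linearly independent. Thus the image of $\mathbb G$ in $\prod_\tau\GL_n$ contains a maximal torus. By (c) and Nakayama's lemma, it acts irreducibly in each factor. Hence it is all of $\prod_\tau\GL_n$. So $V$ is an irreducible representation of $\mathbb G$ whose weights are simple and form one Weyl orbit.

Relation \eqref{eq:ES} holds on $\mathbb G$. Hence each weight of a maximal torus $\mathbb S$ on $H$ is a weight of $V$, and all composition factors of $H$ are isomorphic to $V$. Let $g$ be an element of the unipotent radical centralizing $\mathbb S$. For generic $s\in\mathbb S$, the element $sg$ satisfies a polynomial with distinct roots on $H$. So $g$ acts trivially on $H$. Now the image in $\mathrm{End}\,H$ of the Lie algebra of the unipotent radical has its weights in the root lattice. If it were non-zero, it would have a non-zero vector of weight zero, which we have just excluded. So $H$ is semisimple over $\mathbb G$. \qed

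\section{Sen operators}

In this section we compute the action on $H$ of certain operators which come from the flag variety.

Let $\Fl=G_C/Q$, where $Q\supset B$ has Levi factor $M=\prod_\tau\GL_m\times\GL_m$. Let $\mathcal D$ be the quotient of $\O_\Fl\otimes U(\g)$ by the ideal generated by the bundle of nilradicals. The centre of $\mathcal D$ contains $Z(\m)=U(\h)^{W_M}$, where $\h$ is the abstract Cartan algebra. With the Harish-Chandra normalization,
\[U(\h)=C[Y_{\tau,j}],\qquad Z(\g)=U(\h)^W\subset Z(\m).\]

Let $\pi_{HT}$ be the Hodge--Tate period map from the toroidal compactification at infinite level to the adic space $\Fl$. Put $\M=R\pi_{HT*}\O^{\rm la}$ and $\M^+=R\pi_{HT*}\hat\O^+$, the latter formed on the pro-Kummer-\'etale site. These complexes do not depend on the cone decomposition, and they carry actions of $G(\Q_p)$ and $\mathbb T$. As in \cite[\S4]{BCGP2}, we regard them as complexes of sheaves of solid modules.

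\begin{Theorem}[Rodr\'iguez Camargo {\cite[\S\S6, 7]{RC}}]\label{T:RC}
$\M$ is a complex of $\mathcal D$-modules. For a quasi-compact open $\Omega\subset\Fl$, the complex $R\Gamma(\Omega,\M)$ consists of the derived locally analytic vectors of $R\Gamma(\Omega,\M^+)[1/p]$. The groups $H^i(\Fl,\M)$ are the locally analytic vectors of completed cohomology over $C$. Their Sen operator is, up to sign and an additive constant, the element $\theta=\sum_\tau\sum_{j\le m}Y_{\tau,j}$ of $Z(\m)$.
\end{Theorem}

Here we have numbered the two blocks of $M$ so that the Hodge cocharacter is non-trivial on the first.

A subscript $C$ will denote completed extension of scalars from $E$ to $C$. As $Z(\m)$ commutes with $G(\Q_p)$ and $\mathbb T$, it acts on $H_C$. The subalgebra $Z(\g)$ acts through $Y_{\tau,j}\mapsto y_{\tau,j}$. Let $\Theta_\tau\in\mathfrak{gl}_n(R_C)$ be the Sen operator of $\rho_\tau$ plus $\frac{n-1}2$. By Lemma \ref{L:tri} it is upper triangular with diagonal $(y_{\tau,j})_j$. Let $D_\tau$ denote the action of $\mathfrak{gl}_n(R_C)$ on the factor $\wedge^m\rho_\tau$ of $V_C$.

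\begin{Lemma}\label{L:morita}
There is an isomorphism $H_C\cong V_C\otimes_{R_C}H'$, with $H'$ a non-zero finite $R_C$-module, under which $\sum_{j\le m}Y_{\tau,j}^k$ acts as $D_\tau(\Theta_\tau^k)\otimes1$ for all $\tau$ and $k$.
\end{Lemma}

{\sl Proof:} Put $H_\eta=H_C\otimes\mathrm{Frac}\,\hat\Lambda_C$, which contains $H_C$. By Lemma \ref{L:typic}, $\mathrm{End}\,V_C$ acts on $H_\eta$, and the Sen operator of $H$ is that of $V$.

Let $J=(J_\tau)$ run over the families of $m$-element subsets of $\{1,\dots,n\}$, and put $y_J=\sum_\tau\sum_{j\in J_\tau}y_{\tau,j}$. The space $H_\eta$ has two decompositions indexed by $J$. The first is into eigenspaces of $Z(\m)$, and there $\theta$ acts by $y_J$. The second is induced by the eigenlines of the $\Theta_\tau$, and there the Sen operator acts by $y_J$ plus a constant. The linear forms $\pm y_J$ are all distinct. So Theorem \ref{T:RC} forces the two decompositions to coincide. This proves the formula for the action on $H_\eta$.

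Now consider the $R_C$-module
\[\mathfrak L_\tau=\{Z\in\mathfrak{gl}_n(R_C):D_\tau(Z)H_C\subset H_C\}.\]
It contains all powers of $\Theta_\tau$, because $Z(\m)$ preserves $H_C$. It is stable under conjugation by $\rho_\tau(\Gamma)$, because $\Gamma$ preserves $H_C$. Hence its image in $\mathfrak{gl}_n(C)$ is stable under the connected monodromy group of $\rho_\tau$ at $x$.

This image is everything. For $\mathrm{SL}_n$ it suffices that $\Theta_\tau(x)$ is not scalar. For $\mathrm{Sp}_n$ or $\mathrm{SO}_n$, the algebra $\mathfrak{gl}_n$ is the sum of the scalars, the skew-adjoint matrices and the traceless self-adjoint matrices, and these three summands are irreducible. By Sen's theorem, $\Theta_\tau(x)$ is a scalar plus a skew-adjoint matrix $Z$. As $n\ge6$, the matrix $Z$ has at least three eigenvalues. So $Z\neq0$, and $Z^2$ is self-adjoint and not scalar.

By Nakayama's lemma, $\mathfrak L_\tau=\mathfrak{gl}_n(R_C)$. Since $V_C$ is irreducible at $x$ under $\prod_\tau\mathfrak{gl}_n$, the $D_\tau(Z)$ generate $\mathrm{End}\,V_C$. This matrix algebra therefore preserves $H_C$, and Morita equivalence gives the lemma. \qed

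\medskip
By (b) we can choose $\sigma\in W$ such that $\kappa=\sigma\cdot\lambda$ has the following property: each pair of equal coordinates of $\kappa+\delta$ is divided between the two blocks of $M$. Then $\kappa+\delta$ is $W_M$-regular, so $Z(\m)$ and $U(\h)$ have the same completion at $\kappa+\delta$. For $\alpha\in\Delta_0$, put $e_\alpha=\sigma(\alpha^\vee)\in U(\h)$. This linear function vanishes at $\kappa+\delta$.

Let $H_\kappa$ be the summand of $H_C\otimes_{\hat\Lambda_C}C$ on which $Z(\m)$ has generalized character $\kappa+\delta$. Let $\Cl$ be the Clifford algebra over $C$ on anticommuting generators $\gamma_\alpha$ ($\alpha\in\Delta_0$) with $\gamma_\alpha^2=1$. If the $e_\alpha$ act on a module $Y$ with $e_\alpha^2=0$, then
\[\partial=\sum_{\alpha\in\Delta_0}e_\alpha\otimes\gamma_\alpha\]
has square zero on $Y\otimes\Cl$.

\begin{Lemma}\label{L:nonexact}
The $e_\alpha$ have square zero on $H_\kappa$, and $\ker\partial\neq\mathrm{im}\,\partial$ on $H_\kappa\otimes\Cl$.
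\end{Lemma}

{\sl Proof:} Decompose $R_C^n$ according to the eigenvalues of $\Theta_\tau(x)$. The summands have rank one, except for one summand $V_\alpha$ of rank two for each $\alpha=(\tau;j,j+1)$ in $\Delta_0$. In a basis adapted to Lemma \ref{L:tri},
\[\Theta_\tau|_{V_\alpha}=\begin{pmatrix}y_{\tau,j}&b_\alpha\\0&y_{\tau,j+1}\end{pmatrix}.\]
Since $\rho$ is Hodge--Tate, $\Theta_\tau(x)$ is semisimple. Hence $b_\alpha$ lies in the maximal ideal of $R_C$.

By the choice of $\kappa$, the $\kappa$-part of $V_C$ is $\bigotimes_\alpha V_\alpha$ tensored with a free module of rank one. On it $e_\alpha$ acts as $\pm(2\Theta_\tau-\mathrm{tr}\,\Theta_\tau)|_{V_\alpha}$, as one checks on the generic eigenlines. At the closed point of $\hat\Lambda_C$ we have $y_{\tau,j}=y_{\tau,j+1}$. So Lemma \ref{L:morita} gives
\[H_\kappa\cong H''\otimes\bigotimes_{\alpha\in\Delta_0}C^2,\qquad e_\alpha=\pm2b_\alpha\otimes f_\alpha.\]
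Here $H''$ is a non-zero $R_C$-module of finite length, and $f_\alpha$ is the standard nilpotent matrix in the factor $\alpha$. Take $h\ne0$ in the socle of $H''$, and let $w$ be the tensor product of the second basis vectors. Then $\partial(h\otimes w\otimes1)=0$. But $h\otimes w\otimes 1$ is not a boundary, because $w\notin\sum_\alpha\mathrm{im}\,f_\alpha$. \qed

\section{Localization and slopes}

In this section we define a functor on $D$-modules and evaluate it on three kinds of objects.

Let $\B=G_C/B$ and let $q:\B\to\Fl$ be the projection. We normalize the line bundles $\O(\eta)$ so that $H^0(\B,\O(\eta))$ is the simple module $L(\eta)$ for dominant $\eta$. Verma modules are denoted by $M(\eta)$. The group $B$ acts algebraically on all modules with integral weights in category $\O$.

Let $\tilde D$ be the analogue of $\mathcal D$ on $\B$. Its centre contains $U(\h)$. A $\tilde D$-module has \emph{twist} $\eta$ if $U(\h)$ acts with generalized character $\eta+\delta$, as it does on $\O(\eta)$. For a $Z(\g)$-finite $\g$-module $Y$, the complex $\Loc\,Y=\tilde D\otimes^L_{U(\g)}Y$ is the sum of its parts $\Loc_\eta Y$ of twist $\eta$. We use four standard facts \cite{BB}, \cite{BG}, \cite{Ke}.

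\begin{itemize}
\item[(L1)] If $\eta+\delta$ is regular, then $\Loc_\eta$ and $R\Gamma$ are inverse equivalences between the derived categories of $\g$-modules of generalized infinitesimal character $\eta+\delta$ and of $\tilde D$-modules of twist $\eta$. They identify the actions of the completions of $Z(\g)$ and $U(\h)$.
\item[(L2)] If $Y'$ is finite-dimensional, then $\Loc(Y\otimes Y')$ is filtered by the complexes $\Loc(Y)\otimes\O(\eta)$, where $\eta$ runs over the weights of $Y'$.
\item[(L3)] $Rq_*\tilde D=\mathcal D\otimes_{Z(\m)}U(\h)$.
\item[(L4)] For $y\in W$, let $C_y\subset\B$ be the $B$-orbit of the $T$-fixed point at which $\O(\eta)$ has weight $y\eta$. Let $\nabla_y(\eta)$ be the local cohomology complex of $\O(\eta)$ along $C_y$. Then $R\Gamma(\B,\nabla_y(\eta))$ lies in a single degree. There it is a module in category $\O$ with the character of $M(y\cdot\eta)$.
\end{itemize}

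For a $B$-equivariant complex $\N$ of twist $\kappa$, put
\[\R(\N)=\RHom_{\mathcal D}((Rq_*\N)^{\rm an},\M).\]
Let $\L$ be an equivariant line bundle on $\Fl$, and suppose that $\N\otimes q^*\L=\Loc_\eta Y$. Then $\eta+\delta$ is $W_M$-regular, so $U(\h)$ is \'etale over $Z(\m)$ at this point. By (L3) and adjunction,
\begin{equation}\label{eq:adj}
\R(\N)=\RHom_\g(Y,R\Gamma(\Fl,\M\otimes\L))_\eta.
\end{equation}
The subscript denotes the summand on which $Z(\m)$ has generalized character $\eta+\delta$. The same formula holds over open subsets of $\Fl$.

Let $\nu$ have all its $\tau$-components equal to $(1^m,0^m)$. Fix $k$ so large that $\kappa'+\delta$ is regular, where $\kappa'=\kappa-k\nu$. Let $\L_0$ be the anti-ample bundle on $\Fl$ with $q^*\L_0=\O(-k\nu)$. By (L1), formula \eqref{eq:adj} with $\L=\L_0$ applies to every bounded $\N$. In particular $\R(\N)$ is bounded. It is also a complex of modules over the locally analytic distributions on $B_1=T_1N_0$. For solid representations this is a property rather than an extra structure \cite{RJRC}, so all equivariant maps respect it.

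By the Hahn--Banach theorem there is a distribution $\mathbf e$ on $B_1$ which equals the Haar probability measure on locally constant functions. Put
\[u=[N_0:tN_0t^{-1}]\,\mathbf e\,t\,\mathbf e.\]
This is a natural endomorphism of $\R(\N)$. On a smooth representation it acts as $U$ on the $B_1$-invariants and as zero on their complement. Put $a=x(U)\lambda(t)^{-1}$. As $x$ is ordinary,
\[v_p(a)=-\langle\lambda,t\rangle.\]
Let $\R_a(\N)$ be the fibre of $\R(\N)\to\R(\N)[(u-a)^{-1}]$. This is an exact functor of $\N$, and it vanishes if $u-a$ is bijective on cohomology.

We recall how Verma modules relate to overconvergent cohomology. Let $I=\bar N_1B_1$ be a compact open subgroup with Iwahori factorization, with $\bar N_1\equiv1\bmod p$. Let $A(\xi)$ be the space of locally analytic functions $f$ on $I$ with $f(gb)=\xi(b)f(g)$ for $b\in B_1$. Let $\Pi$ be a complex of solid representations of $I$, with derived locally analytic vectors $\Pi^{\rm la}=R\Gamma(I,\Pi\otimes C^{\rm la}(I))$. The Poincar\'e lemma on $B_1$ shows that $\mathrm{Ext}^i_\g(M(\xi),\Pi^{\rm la})$ is smooth, and that
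\begin{equation}\label{eq:oc}
\mathrm{Ext}^i_\g(M(\xi),\Pi^{\rm la})^{B_1}=H^i(I,\Pi\otimes A(\xi)).
\end{equation}
Suppose that the action on $\Pi$ extends to the monoid generated by $I$ and $t$. Let $t$ act on $A(\xi)$ by $(tf)(\bar n)=f(t^{-1}\bar nt)$ for $\bar n\in\bar N_1$. Then $U$ on the left of \eqref{eq:oc} corresponds to $\xi(t)^{-1}[ItI]$ on the right.

\begin{Lemma}\label{L:slope}
Let $\Pi=\Pi^+[1/p]$, where $\Pi^+$ is derived $p$-complete and carries an action of the monoid generated by $I$ and $p^{-c}t$. If $v_p(a)<c-\langle\xi,t\rangle$, then $U-a$ is bijective on \eqref{eq:oc}.
\end{Lemma}

{\sl Proof:} The space $A(\xi)$ is the union of the Banach spaces $A_s$ of $s$-analytic functions. Their unit balls $A_s^+$ are stable under $I$ and $t$. So $p^{-c}[ItI]$ acts on the derived $p$-complete complex $R\Gamma(I,\Pi^+\hat\otimes A_s^+)$. By hypothesis, $U/a$ is this operator times a scalar of positive valuation. Hence $1-U/a$ is invertible. Now invert $p$ and let $s$ grow. \qed

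\begin{Lemma}\label{L:cells}
If $y\cdot\kappa\ne\lambda$, then $\R_a(\nabla_y(\kappa))=0$.
\end{Lemma}

{\sl Proof:} Embed $\Fl$ in the space of lines of $\mathsf E=H^0(\Fl,\L_0^{-1})^\vee$, so that $\L_0$ is the tautological bundle. The standard lattice gives norms on $\mathsf E$ and on $\L_0$. Put $c=-k\langle y\nu,t\rangle$. Write $\mathsf E=\mathsf E_{\ge c}\oplus\mathsf E_{<c}$ according to the valuations of the eigenvalues of $t$.

The subspace $\mathsf E_{\ge c}$ is $B$-stable. It contains the image of the $T$-fixed point of $C_y$, which is a line of weight $-ky\nu$. Hence $Rq_*\nabla_y(\kappa)$ is supported in $\mathbb P(\mathsf E_{\geq c})$. We may therefore compute $\R(\nabla_y(\kappa))$ over the quasi-compact open set
\[\Omega=\{[e]\in\Fl:\ |e_{<c}|\le|p|\,|e_{\ge c}|\}.\]
This set is stable under $I$ and $t^{-1}$. If $[e]$ and $[te]$ both lie in $\Omega$, then
\[|te|=|te_{\ge c}|\le|p|^c|e|.\]
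Thus $I$ and $p^{-c}t$ act on $\Pi^+=R\Gamma(\Omega,\M^+\otimes\L_0^+)$, where $\L_0^+$ is the unit ball of $\L_0$.

By (L1) and (L4), $\nabla_y(\kappa')$ is a shift of $\Loc_{\kappa'}Y$, where $Y$ has the character of $M(y\cdot\kappa')$. By \eqref{eq:adj} and Theorem \ref{T:RC}, $\R(\nabla_y(\kappa))$ is then a shift of a summand of $\RHom_\g(Y,\Pi^{\rm la})$. The module $Y$ lies in the triangulated category generated by the $M(\xi)$ with $\xi\le y\cdot\kappa'=y\cdot\kappa-ky\nu$. For such $\xi$,
\[c-\langle\xi,t\rangle\ \ge\ -\langle y\cdot\kappa,t\rangle\ >\ -\langle\lambda,t\rangle=v_p(a).\]
The second inequality holds because $\lambda+\delta$ is dominant, so that $\lambda-y\cdot\kappa$ is a non-zero sum of positive roots. Lemma \ref{L:slope} finishes the proof. \qed

\medskip
Call a system of eigenvalues of $\mathbb T$ \emph{classical} if it occurs, for some $K_p$, in the coherent cohomology of the canonical extension of an automorphic vector bundle to $\Sh_{K^pK_p}^{\rm tor}$.

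\begin{Lemma}\label{L:classical}
The cohomology of $\R_a(\O(\kappa))$ is finite-dimensional, and every system of eigenvalues of $\mathbb T$ in it is classical.
\end{Lemma}

{\sl Proof:} By (L1) and Bott's theorem, $\O(\kappa')$ is a shift of $\Loc_{\kappa'}Y$ with $Y$ finite-dimensional. By \eqref{eq:adj}, $\R(\O(\kappa))$ is a shift of a summand of $R\Gamma(\g,R\Gamma(\Fl,\M\otimes\L_0)\otimes Y^\vee)$. The cohomology groups of this complex are smooth representations of $G(\Q_p)$. Their $K_p$-invariants are the pro-Kummer-\'etale cohomology groups of $\pi_{HT}^*(\L_0\otimes Y^\vee)$ on $\Sh^{\rm tor}_{K^pK_p}$.

Filter $\L_0\otimes Y^\vee$ by equivariant bundles whose graded pieces come from representations of $M$. These pieces pull back to automorphic vector bundles tensored with $\hat\O$, and the higher direct images of $\hat\O$ on the Kummer \'etale site are the bundles $\Omega^i(\log)$, up to Tate twist (see \cite[\S\S2, 4]{RC}). So the representations are admissible and have only classical eigenvalues.

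Finally, $U$ is locally nilpotent on the $B_1$-invariants of a smooth representation modulo the $I$-invariants. Hence $\R_a$ extracts a finite-dimensional generalized eigenspace. \qed

\medskip
Let $\mathfrak p$ be the kernel of $x$ on $\mathbb T\otimes C$.

\begin{Lemma}\label{L:verma}
The group $H^i(\R_a(\Loc_\kappa M(\lambda)))_{\mathfrak p}$ vanishes for $i\neq d$. For $i=d$ it is finite-dimensional, and its dual has $H_\kappa$ as a direct summand over $Z(\m)$.
\end{Lemma}

{\sl Proof:} Apply \eqref{eq:adj} with $\L$ trivial. By \eqref{eq:oc}, the $B_1$-invariants in cohomology form the $\kappa$-part of the Betti cohomology of $\Sh_{K^pI}$ with coefficients in $A(\lambda)$. This has slope decompositions \cite{Ha}. So $\R_a$ extracts the generalized $a$-eigenspace, which is finite-dimensional.

After localizing at $\mathfrak p$, only the summand for $\bar x$ remains. As $\tilde H^{\rm la}$ is a sum of copies of $C^{\rm la}(K_p,E)$, that summand is $\mathrm{Hom}_\g(M(\lambda),\tilde H_C^{\rm la})^{B_1}$, in degree $d$. Its generalized eigenspace for $\mathbb T$ and $T(\Q_p)$ at $x$ is dual to $H_C\otimes_{\hat\Lambda_C}C$. \qed

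\section{Classicality}\label{s:class}

We now combine the results of the last two sections.

\begin{Theorem}\label{T:class}
The system of eigenvalues $x$ of $\mathbb T$ is classical.
\end{Theorem}

{\sl Proof:} Suppose not. Let $\omega$ be the sum of the fundamental weights for the roots in $\Delta_0$. Then $\lambda_0=\lambda+\omega$ is dominant. Put $\kappa_0=\sigma\cdot\lambda_0=\kappa+\sigma\omega$. For $Y$ in the block of category $\O$ containing $L(\lambda_0)$, define
\[\cF^i(Y)=H^i\big(\R_a(\Loc_{\kappa_0}Y\otimes\O(-\sigma\omega))\big)_{\mathfrak p}.\]
This is a contravariant cohomological functor, and $\cF^i(Y)=0$ for large $|i|$.

\medskip
\noindent\emph{Step 1: $\cF$ vanishes on $L(\lambda_0)$ and on $L(w\cdot\lambda_0)$ for $w\notin W_0$.}

By Bott's theorem and (L1), $\Loc_{\kappa_0}L(\lambda_0)$ is a shift of $\O(\kappa_0)$. So the first claim follows from Lemma \ref{L:classical} and our assumption.

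For $w\notin W_0$, put $y=w\sigma^{-1}$. Then $y\cdot\kappa=w\cdot\lambda\neq\lambda$. By Lemma \ref{L:cells}, $\cF$ vanishes on the module given by $R\Gamma(\B,\nabla_y(\kappa_0))$. This module has the character of $M(w\cdot\lambda_0)$. Its composition factors are $L(w\cdot\lambda_0)$, once, and certain $L(w'\cdot\lambda_0)$ with $w'>w$ in the Bruhat order. Such $w'$ are not in $W_0$. The claim follows by descending induction.

\medskip
\noindent\emph{Step 2: translation from the walls.}

Let $P$ be the summand of $M(\lambda)\otimes L(\omega)$ in the block of $L(\lambda_0)$. Suppose that $w(\lambda+\delta)+\eta=\lambda_0+\delta$, with $w\in W$ and $\eta$ a weight of $L(\omega)$. Since $w(\lambda+\delta)\le\lambda+\delta$ and $\eta\le\omega$, we must have $w\in W_0$ and $\eta=\omega$. This has two consequences. First, $P$ is filtered by the $M(s\cdot\lambda_0)$ with $s\in W_0$, each occurring once. Second, by (L2),
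\[\Loc_{\kappa_0}P=\Loc_\kappa M(\lambda)\otimes\O(\sigma\omega).\]
Thus $\cF^i(P)$ is the group in Lemma \ref{L:verma}.

By (L1), the action of $e_\alpha$ on $\Loc_\kappa M(\lambda)$ comes from an endomorphism of $P$, again denoted $e_\alpha$. It is the element of the completed centre of $U(\g)$ given near $\lambda_0$ by the function $\xi\mapsto\langle\xi+\delta,\alpha^\vee\rangle-1$.

For $Y$ in the block, let $Y^{\rm top}$ be the sum of the weight spaces with weights in $\lambda_0+\Z\Delta_0$. This is an exact functor to modules over the Levi subalgebra with simple roots $\Delta_0$. As a module over $\prod_{\alpha\in\Delta_0}\mathfrak{sl}_2$,
\[P^{\rm top}=\bigotimes_{\alpha\in\Delta_0}P_\alpha,\qquad P_\alpha=M(-1)\otimes C^2.\]
The $\mathfrak{sl}_2$-module $P_\alpha$ is the projective cover of $M(-2)$. Its weight $0$ has multiplicity one, and its weights $-2,-4,\dots$ have multiplicity two. Let $\Omega_\alpha$ be the Casimir operator, normalized to be $(j+1)^2$ on $M(j)$. Then $\Omega_\alpha-1$ has square zero on $P_\alpha$, and its image is the socle $M(-2)$.

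The centre of $U(\g)$ acts on $P^{\rm top}$ through the Harish-Chandra map to the centre for the Levi subalgebra. Therefore
\[e_\alpha=\sqrt{\Omega_\alpha}-1=\tfrac12(\Omega_\alpha-1)\quad\text{on }P^{\rm top}.\]
As $P^{\rm top}$ generates $P$, we get $e_\alpha^2=0$ on $P$. Moreover, every weight space of $P^{\rm top}$, other than that of weight $\lambda_0$, is free over $C[e_\alpha]/(e_\alpha^2)$ for some $\alpha$, with the other $e_\beta$ acting on the other tensor factors.

\medskip
\noindent\emph{Step 3: $\cF$ vanishes on the homology of $\partial$ on $P\otimes\Cl$.}

On a weight space as above, choose an operator $e_\alpha^*$ on the factor $\alpha$ with $e_\alpha e_\alpha^*+e_\alpha^*e_\alpha=1$. Then $e^*_\alpha\otimes\gamma_\alpha$ is a contracting homotopy for $\partial$. Hence $(\ker\partial/\mathrm{im}\,\partial)^{\rm top}$ has no weight other than $\lambda_0$. So $\ker\partial/\mathrm{im}\,\partial$ has no composition factor $L(s\cdot\lambda_0)$ with $1\ne s\in W_0$. Step 1 applies to all the remaining composition factors.

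\medskip
\noindent\emph{Step 4: the contradiction.}

By Step 3, restriction identifies $\cF^i(\ker\partial)$ with $E^i:=\cF^i(\mathrm{im}\,\partial)$. The sequence $0\to\ker\partial\to P\otimes\Cl\to\mathrm{im}\,\partial\to0$ then gives a long exact sequence
\[\cdots\to E^i\to\cF^i(P\otimes\Cl)\to E^i\to E^{i+1}\to\cdots.\]
By Lemma \ref{L:verma}, $\cF^i(P\otimes\Cl)$ vanishes for $i\ne d$. Since $E^i=0$ for large $|i|$, it follows that $E^i=0$ for all $i\ne d$. We are left with
\[0\to E^d\to\cF^d(P\otimes\Cl)\to E^d\to0,\]
where the surjection followed by the injection is the map induced by $\partial$. Thus this map has kernel equal to its image. Dualizing and using Lemma \ref{L:verma}, we find that $\ker\partial=\mathrm{im}\,\partial$ on $H_\kappa\otimes\Cl$. This contradicts Lemma \ref{L:nonexact}. \qed

\section{Automorphy}

In this section we pass to $\GL_n$ and prove Theorems \ref{T:lift} and \ref{T:pot}.

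Following Fakhruddin and Pilloni, a cuspidal representation of $\GL_r$ is \emph{weakly regular} if no entry of its infinitesimal character occurs more than twice at any embedding. An essentially (conjugate) self-dual one is \emph{odd} if the Asai, symmetric square or exterior square $L$-function which has a pole at $s=1$ is the one that does so in regular weight. We abbreviate ``cuspidal, algebraic, weakly regular, essentially (conjugate) self-dual and odd'' to \emph{good}.

\begin{Theorem}[{\cite[\S9]{FP}}]\label{T:FP}
A good representation of $\GL_r$ over a totally real or CM field has an associated $p$-adic Galois representation, which matches it at almost all places.
\end{Theorem}

\begin{Lemma}\label{L:cusp}
In the situation of section \ref{s:hida}, $\rho$ corresponds to a good representation.
\end{Lemma}

{\sl Proof:} By Theorem \ref{T:class} and Su's description of coherent cohomology \cite{Su}, the eigenvalues $x$ belong to an automorphic representation of $G$ which contributes to the cohomology of an automorphic vector bundle. Its infinitesimal character is $\eta+\delta$ for an $M$-dominant integral weight $\eta$. So the entries lie in $\frac12+\Z$, and each occurs at most twice.

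Apply \cite{Mok} to the cuspidal support. We get an isobaric sum $\boxplus\,\pi_i$ on $\GL_n$ which matches $\rho$ and has this infinitesimal character. As $\rho$ is pure, all the cuspidal representations $\pi_i$ are unitary.

The $\pi_i$ coming from the unitary factor of the Levi subgroup are conjugate symplectic. They are therefore good up to a twist, and Theorem \ref{T:FP} gives their Galois representations. The others occur in pairs $\pi_i,\pi_i^{c\vee}$. By Clozel's purity lemma, the two members of a pair have the same infinitesimal character. So they are regular, and they have Galois representations by \cite{HLTT}. Since $\rho$ is irreducible, there is only one $\pi_i$, and it is good. \qed

\begin{Lemma}\label{L:descent}
Let $F_1/F$ be a solvable extension, each of the two fields being totally real or CM. Let $\rho$ satisfy (a) and (c). If $\rho|_{G_{F_1}}$ corresponds to a good representation, then so does $\rho$.
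\end{Lemma}

{\sl Proof:} We may assume that $F_1/F$ is cyclic of prime degree. The good representation $\pi_1$ is Galois invariant by strong multiplicity one. By \cite{AC} it is the base change of a cuspidal $\pi$, which is algebraic and weakly regular.

By (c), $\rho|_{G_{F_1}}$ has no non-trivial self-twist. So the multiplier of $\pi_1$ is determined by $\mu$ and comes from $F^+$. The $L$-function which expresses the oddness of $\pi_1$ therefore factors into $L$-functions of $\pi$. If $F$ and $F_1$ are of the same kind, the factors are the corresponding $L$-functions twisted by the characters of $\mathrm{Gal}(F_1^+/F^+)$, which are totally even. If $F_1/F$ is a CM quadratic extension, they are the symmetric square and exterior square $L$-functions, with multipliers of opposite signs.

In each case one factor has a pole at $s=1$, and this says that $\pi$ is good. The Galois representation of $\pi$ agrees with $\rho$ on $G_{F_1}$, where both are irreducible. Hence a twist of $\pi$ corresponds to $\rho$. \qed

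\medskip
Lemmas \ref{L:cusp} and \ref{L:descent} prove Theorem \ref{T:lift}, with a good $\pi$.

\medskip
{\sl Proof of Theorem \ref{T:pot}:} Let $L$ be the normal closure of the field cut out by $\bar\rho$ and $\zeta_p$. Choose an imaginary quadratic field $F_0\not\subset L$. By (a) and (d), the potential ordinary automorphy theorem \cite[Prop.~3.3.1]{BLGGT} applies over $\tilde FF_0$. It gives a CM field $F'\supset\tilde FF_0$, Galois over $F_0$ and linearly disjoint from $L$ over $\tilde F$, over which $(\bar\rho,\bar\mu)$ is ordinarily automorphic in regular weight.

As $F'$ is stable under complex conjugation, it is Galois over $\Q$. Linear disjointness then shows that (d) holds over $F'$, and (a)--(c) are preserved by restriction. So Theorem \ref{T:lift} applies over $F'$, and Lemma \ref{L:descent} gives automorphy over each $F''$. By Brauer's induction theorem, $L(\rho,s)$ is, up to finitely many Euler factors, a product of integral powers of cuspidal $L$-functions over such fields $F''$. \qed

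\section{K3 surfaces and abelian fourfolds}

It remains to verify (a)--(d) in the two geometric cases.

\medskip
{\sl Proof of Theorem \ref{T:K3}:} Write $T_p$ for the representation on $T_X\otimes\Q_p(1)$. By the theorems of Zarhin, Tankeev and Andr\'e, the image of $G_K$ is Zariski dense in $\mathrm{SO}_6$. For large $p$, its reduction contains the commutator subgroup of $\mathrm{SO}(T_X/p)$ (see \cite{CM} for both statements).

\smallskip
\emph{Choice of $p$.} Let $w$ be a good place of $K$ of degree one over $p$. The trace $a_w$ of Frobenius on $T_X$ is an integer with $|a_w|\le6p$. If the reduction is not ordinary, then $p\mid a_w$, so the trace on $T_X(1)$ takes one of $13$ values. Next, the Frobenius eigenvalues have bounded degree over $\Q$. So if a root of $\mathrm{SO}_6$ takes a root of unity as its value on Frobenius, the order of that value is bounded.

Both conditions define proper closed subsets of $\mathrm{SO}_6$. By Chebotarev's theorem, applied at one auxiliary prime, they hold only for a set of $w$ of density zero. We choose a large $p$, completely split in $\tilde K$, such that neither holds at any $w\mid p$.

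\smallskip
\emph{The representation.} Over $\overline\Q_p$ we have $\mathrm{PSO}_6=\mathrm{PGL}_4$. As $K$ is CM and the Hodge cocharacter is the same at all embeddings, the projectivization of $T_p|_{G_K}$ has a geometric lift $\rho:G_K\to\GL_4(\overline\Q_p)$ by \cite[Thm.~3.2.10]{Pat}. Then $\wedge^2\rho\cong T_p\otimes\chi$ for an algebraic character $\chi$. So $\rho$ is pure, its weights have the form $(h,h,h+1,h+1)$, and (c) holds.

A complex conjugation $c$ acts on $\mathfrak{sl}_4=\wedge^2T_p$ by an outer involution. Hence $\rho^c$ is a twist of $\rho^\vee$. The twisting character is $c$-invariant, so it extends to $G_F$. The resulting pairing is symmetric if the involution has fixed algebra $\mathfrak{so}_4$, and alternating if it has fixed algebra $\mathfrak{sp}_4$. Since $c$ has signature $(3,3)$ on $T_p$, the fixed algebra has dimension $6$. So the pairing is symmetric, which proves (a).

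At $w\mid p$ the representation $T_p$ is ordinary. It has an invariant isotropic line, and the middle graded piece, of rank $4$, is unramified. Accordingly $\rho|_{G_{K_w}}$ is block triangular, with two blocks of size two which are projectively unramified. We triangularize the blocks. Within a block, the ratio of the two characters is unramified, and its value on Frobenius is the value of a root of $\mathrm{SO}_6$ on crystalline Frobenius. By Katz--Messing and the choice of $p$, it has infinite order. Characters from different blocks have different weights. This proves (b).

For large $p$, the projective image of $\bar\rho$ on $G_{\tilde K}$ contains an irreducible non-abelian simple subgroup of index at most $4$. So $\bar\rho$ is irreducible over $\tilde K(\zeta_p)$. By Goursat's lemma, the abelianization of $\mathrm{Gal}(K^{\rm ad}/\tilde K)$ has exponent dividing $4$. As $\tilde K(\zeta_p)/\tilde K$ is cyclic of degree $p-1$, we obtain (d).

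\smallskip
\emph{Conclusion.} Theorem \ref{T:pot} applies to $\rho$. By Kim's exterior square transfer \cite{Kim}, $T_p$ is automorphic over each of the fields $F''$ in that theorem. Brauer's theorem gives the continuation of $L(T_p|_{G_K},s)$. The remaining factors of $\zeta(X_K,s)$ are shifted Artin $L$-functions. \qed

\medskip
{\sl Proof of Theorem \ref{T:Weil}:} Let $\mathcal K$ be the endomorphism field. For $p$ split in $\mathcal K$, we have $H^1(A,\Q_p)=\mathrm{Ind}_K^F\rho$ with $\rho$ of dimension $4$ and weights $(0,0,1,1)$. The polarization gives the symmetric pairing $\langle x,cy\rangle$, so (a) holds. Condition (c) holds with $\mathrm{SL}_4$ by \cite{MZ}. By \cite{CM}, the image of $\bar\rho$ contains $\mathrm{SL}_4(\F_p)$ for large split $p$, and (d) follows as above.

Let $w\mid p$ be a good place of degree one, and let $a_w\in\O_{\mathcal K}$ be the trace of Frobenius on $\wedge^2_{\mathcal K}H^1(A)$. Then $|a_w|\le6p$. The slopes at the two primes of $\mathcal K$ above $p$ are exchanged by $s\mapsto1-s$. So if $A$ is not ordinary at $w$, then $a_w$ is divisible by both primes, and $a_w/p$ lies in a fixed finite set. The trace on $\wedge^2$ is non-constant on every coset of $\mathrm{SL}_4$ in $\GL_4$. Hence such $w$ have density zero. The same holds for those $w$ at which a ratio of two eigenvalues is a root of unity. We can therefore choose a large $p$, completely split in $\tilde K\mathcal K$, for which (b) holds. Now apply Theorem \ref{T:pot} to $L(H^1(A),s)=L(\rho,s)$. \qed

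\end{document}
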